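\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Q}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}\newcommand{\IN}{\mathbb N}
\newcommand{\IZ}{\mathbb Z}\newcommand{\IA}{\mathbb A}\newcommand{\IK}{\mathbb K}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}\newcommand{\fv}{\mathfrak v}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fm}{\mathfrak m}
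\newcommand{\fp}{\mathfrak p}
\newcommand{\sg}{\mathsf g}\newcommand{\sh}{\mathsf h}
\newcommand{\vp}{\varphi}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}\newcommand{\De}{\Delta}
\newcommand{\llb}{[\![}\newcommand{\rrb}{]\!]}
\newcommand{\tG}{\widetilde G}\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\Sch}{\mathfrak C(K\backslash G/K)}

\begin{document}

\title[The Schwartz correspondence for arbitrary growth]
{The Schwartz correspondence for Gelfand pairs of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the spherical transform of a Gelfand pair $(G,K)$ identifies the bi-invariant Schwartz functions, in the $L^2$ sense of Harish-Chandra, with the restrictions of Schwartz functions to the joint spectrum $\Sigma\subset\IR^\ell$ of the invariant differential operators. We prove that it does for every connected real algebraic group $G$. The group may have exponential growth and discrete series, and no classification of Gelfand pairs is used.

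In general, $\Sigma$ has infinitely many semialgebraic sheets, which may meet and accumulate. We control them by a composite function theorem for arbitrarily many polynomial mappings. The loss of differentiability does not depend on the number of mappings, and the constants are polynomial in the height of their coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
This article concerns an extension problem for $\cC^\infty$ functions that comes from harmonic analysis. Let $(G,K)$ be a \emph{Gelfand pair}: $G$ is a connected Lie group, $K$ is a compact subgroup, and the algebra of invariant differential operators on $G/K$ is commutative. The problem compares the following two objects.

\medskip\noindent
\emph{The spectrum.} Choose symmetric generators $D_1,\ldots,D_\ell$ of this algebra. A spherical function $\vp$ is determined by its eigenvalues $\xi(\vp)=(\xi_1,\ldots,\xi_\ell)$. The mapping $\vp\mapsto\xi(\vp)$ takes the support of the Plancherel measure homeomorphically onto a closed set $\Sigma\subset\IR^\ell$ \cite{Fer07}, the joint spectrum of the $D_j$ on $L^2(K\backslash G/K)$. Let $\cS(\Sigma)$ be the space of restrictions to $\Sigma$ of Schwartz functions on $\IR^\ell$, with the quotient topology.

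\medskip\noindent
\emph{The Schwartz space.} Fix an invariant Riemannian metric on $G/K$, with Laplacian $\mathcal L\geq0$. Let $|g|$ be the distance from $gK$ to $K$. Let $\Sch$ be the Fr\'echet space of smooth bi-invariant functions $f$ such that $(1+|g|)^s\mathcal L^jf\in L^2(G)$ for all $s,j$. By elliptic regularity, it is preserved by the $D_j$. For reductive $G$, this is the bi-invariant part of Harish-Chandra's Schwartz space (cf.\ \cite{Ber88}). For $G$ of polynomial growth, it is the usual Schwartz space.

\medskip
The \emph{spherical transform} is $\cG f(\xi(\vp))=\int_Gf(g)\vp(g^{-1})\,dg$.

\begin{Q}\label{q:S}
Is $\cG$ an isomorphism of $\Sch$ onto $\cS(\Sigma)$?
\end{Q}

If $G/K$ is a symmetric space of noncompact type, then $\Sigma$ is the image of a single polynomial mapping. The answer is then yes, by Harish-Chandra's theorem \cite{HC66} (see also \cite{Ank91}) together with Schwarz's theorem on smooth invariants \cite{Sch75}.

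For $G$ of polynomial growth, Problem \ref{q:S} is the \emph{Schwartz correspondence} problem, or \emph{property} (S), of Astengo, Di Blasio, Fischer, Ricci and Yakimova. Positive answers have been given for Heisenberg groups \cite{ADR09}, for families of nilpotent pairs taken from Vinberg's classification \cite{FRY12,FRY18}, for compact pairs \cite{ADR21}, and for the strong pairs of some motion groups of low dimension \cite{ADR24}. These papers assume polynomial growth because they use the spectrum of $L^1(K\backslash G/K)$, which is not real in general; see \cite[\S4]{ADR21}.

With the $L^2$ spectrum, the question makes sense for every pair, and our purpose is to remove the growth assumption. The spectrum then contains sheets of various dimensions that come from discrete series. For reductive $G$, Arthur's theorem \cite{Art75} describes the transform on each series of representations. It does not assert that the resulting functions fit together into a smooth function of $\xi$. We know of no earlier general result on Problem \ref{q:S} for exponential growth, beyond symmetric spaces.

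We call a Gelfand pair \emph{standard} if
\[
G=G_1\times G_2,\qquad G_2=N\rtimes M_2,
\]
where $G_1$ is connected and semisimple with finite centre, $N$ is connected, simply connected and nilpotent, and $M_2$ is compact and connected. The subgroup $K$ need not be connected, nor a product. By Vinberg's structure theorem \cite{Vin01}, \cite[Thm.\,13.3.20]{Wol07}, a Gelfand pair in which $G$ is the identity component of a real linear algebraic group, acting effectively on $G/K$, is finitely covered by a standard pair with the same space $G/K$.

\begin{thm}\label{thm:main}
For every standard Gelfand pair, $\cG$ is an isomorphism of $\Sch$ onto $\cS(\Sigma)$.
\end{thm}

The pair $(G,K)$ is a \emph{strong} Gelfand pair if $(G\times K,\operatorname{diag}K)$ is a Gelfand pair. Applying the theorem to the latter, we get the following.

\begin{cor}
Let $G=SO_0(n,1)$ or $SU(n,1)$, and let $K$ be a maximal compact subgroup. The $K$-central part of Harish-Chandra's Schwartz algebra is isomorphic, by the spherical transform, to $\cS(\Sigma)$, where $\Sigma$ is the spectrum of the strong pair. The same holds for the motion groups $\IR^n\rtimes SO(n)$ and $\IC^n\rtimes U(n)$, in every dimension.
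\end{cor}

We do not treat pairs that are not standard, such as covering groups with infinite centre. The main point of Theorem \ref{thm:main} is the following local estimate. We write $B_R=\{|\xi|\leq R\}$.

\begin{thm}\label{thm:local}
Let $(G,K)$ be standard. There is $c_0$ such that the functions $(1+|g|)^{-c_0}\vp$, $\xi(\vp)\in\Sigma$, are bounded in $L^2(G)$. For every $m\in\IN$, there are $C,c$ with the following property. If $f\in\Sch$ and $R\geq2$, then there is $F\in\cC^\infty(\IR^\ell)$ such that $F=\cG f$ on $\Sigma\cap B_R$ and
\[
\|F\|_{\cC^m(B_R)}\leq CR^c\,\|(1+|g|)^cf\|_2 .
\]
\end{thm}

Theorem \ref{thm:local} rests on a statement about polynomial mappings. Fix positive integers $d,e,q$, and a real number field with a basis $\kappa_1,\kappa_2,\ldots$ over $\mathbb Q$. A polynomial mapping $\psi:\IR^e\to\IR^d$ has \emph{height} $\leq H$ if it has degree $\leq q$ and each coefficient has the form $\sum n_i\kappa_i/n_0$, with integers $|n_i|\leq H$. Let $Q=[0,1]^e$. Given a finite family $\Psi$ of such mappings, set
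\[
X=\bigcup_{\psi\in\Psi}\psi(Q),\qquad \|F\|_{\Psi,r}=\max_{\psi\in\Psi}\|F\circ\psi\|_{\cC^r(Q)}.
\]

\begin{thm}\label{thm:comp}
For every $m\in\IN$, there are $r,c$ with the following property. Let $H\geq2$, and let $\Psi$ be any finite family of mappings of height $\leq H$. If $F\in\cC^\infty(\IR^d)$, then there is $F'\in\cC^\infty(\IR^d)$ such that $F'=F$ on $X$ and
\[
\|F'\|_{\cC^m(\IR^d)}\leq H^c\,\|F\|_{\Psi,r}.
\]
Moreover, the tuples $(F\circ\psi)_{\psi\in\Psi}$ form a closed subspace of $\cC^\infty(Q)^\Psi$.
\end{thm}

\begin{rmk}
For a fixed family $\Psi$, this is a case of the composite function theorem of Bierstone and Milman \cite{BM82}. We need the independence of $r$ and $c$ from $\Psi$. The method is that of Bierstone, Campesato and Milman \cite{BCM21}, which goes back to \cite{BMP96}. One puts Taylor polynomials in normal form with respect to the diagram of initial exponents of the relations. A Chevalley estimate shows that the normal forms make up a Whitney field, and one inducts on dimension, paying for {\L}ojasiewicz inequalities by a loss of derivatives. Each step involves only boundedly many points at a time, and this is what allows arbitrarily many mappings.

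We borrow three further ideas. The use of Markov's inequality to extend a rapidly converging series is due to Paw{\l}ucki and Ple\'sniak \cite{PP86}. Truncation of a Schwartz function to get transforms of exponential type is in the spirit of \cite{Ank91}. Polynomial dependence of eigenvalues on highest weights is well known for multiplicity-free spaces \cite{Kno98}.
\end{rmk}

Sections \ref{sec:diag}--\ref{sec:comp} contain the proof of Theorem \ref{thm:comp}, and Sections \ref{sec:models} and \ref{sec:local} that of Theorem \ref{thm:local}. The inverse transform is constructed in Section \ref{sec:inverse}. First, we deduce the main theorem from these results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Compactly supported functions are dense in $\Sch$. By the first assertion of Theorem \ref{thm:local}, it follows that $\cG f$ is continuous, that it agrees with the Plancherel transform of $f$, and that $\cG(D_jf)=\xi_j\cG f$. In particular, $\cG$ is injective.

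Let $\{\chi_i\}_{i\geq0}$ be a dyadic partition of unity on $\IR^\ell$, with $\chi_i$ supported in $B_{2^{i+1}}$, and vanishing on $B_{2^{i-1}}$ if $i\geq1$. Given $m$, choose $k$ with $2k\geq c+m+1$. Apply Theorem \ref{thm:local} to $(1+\sum D_j^2)^kf$, with $R=2^{i+1}$, and multiply the result by $\chi_i(1+|\xi|^2)^{-k}$. We get a smooth function $F_{i,m}$, supported in $\operatorname{supp}\chi_i$ and equal to $\chi_i\cG f$ on $\Sigma$, such that
\[
\|F_{i,m}\|_{\cC^m}\leq C(f,m)\,2^{-i(m+1)}.
\]
Let $m_i\to\infty$ so slowly that $C(f,m_i)\leq2^i$ for large $i$. Then $\sum_iF_{i,m_i}$ is a Schwartz extension of $\cG f$.

By Proposition \ref{prop:inverse}, $\cG$ is therefore a bijection onto $\cS(\Sigma)$, with continuous inverse. The open mapping theorem completes the proof.
\end{proof}

\section{The diagram of initial exponents and a Chevalley estimate}\label{sec:diag}

\begin{notation}
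Let $y=(y_1,\ldots,y_d)$ and $t=(t_1,\ldots,t_e)$. Let $\pi_k$ denote truncation of a series after degree $k$. We order the $\be\in\IN^d$ by the lexicographic order of $(|\be|,\be_1,\ldots,\be_d)$. The \emph{initial exponent} of a nonzero series is the least element of its support.

Let $I\subset\IR\llb y\rrb$ be an ideal containing a power of $(y)$. Its \emph{diagram} is the set of initial exponents of its nonzero elements. We write $\De(I)$ for the complement of the diagram, a finite set. For $S\subset\IN^d$, let $\IR[y]^S$ denote the span of the $y^\be$, $\be\in S$.
\end{notation}

\begin{lemma}\label{lem:diag}
Let $I$ be as above, and let $\De=\De(I)$.
\begin{enumerate}
\item $\IR\llb y\rrb=I\oplus\IR[y]^\De$, and $\IR[y]^\De$ is stable under translations.
\item $\De$ depends only on which sets of monomials are independent modulo $I$.
\item An element of $\pi_kI$ supported in $\De$ is zero. If $\pi_kI=\pi_kI'$, then $\De(I)$ and $\De(I')$ agree in degrees $\leq k$.
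\end{enumerate}
\end{lemma}

\begin{proof}
The direct sum comes from Gaussian elimination. The diagram is stable under addition of $\IN^d$, so $\IR[y]^\De$ is stable under differentiation, hence under translation. For (2), $\be\in\De$ if and only if $y^\be$ is independent of the later monomials modulo $I$. For (3), a nonzero truncation has the same initial exponent as the series itself.
\end{proof}

Let $\mathcal P$ be the affine space of polynomial mappings $\psi:\IR^e\to\IR^d$ of degree $\leq q$ with $\psi(0)=0$. The next estimate holds for \emph{all} subsets of $\mathcal P$ at once.

\begin{lemma}\label{lem:chev}
For every $k$, there is $r(k)\geq k$ with the following property. Let $A\subset\mathcal P$ and $P\in\IR\llb y\rrb$. Suppose that $P\circ\psi\in(t)^{r(k)+1}$ for all $\psi\in A$. Then there is a convergent series $P'$ such that $\pi_kP'=\pi_kP$ and $P'\circ\psi=0$ for all $\psi\in A$.
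\end{lemma}

We will use the nested approximation theorem \cite{Pop86}, \cite[Thm.\,3.1]{CPR19}, in the following form. Consider a linear system with polynomial coefficients in variables $(y,z)$, over any field. Suppose it has a formal solution in which certain unknowns depend only on $y$. Then it has a solution in algebraic power series, with the same constraint, that agrees with the given one to any prescribed order.

\begin{proof}
We use an ultraproduct, as in \cite{BDLD79}. Suppose that $(A_r,P_r)$ is a counterexample with $r$ in place of $r(k)$, for each $r\geq k$. Let $\IK$ be a nonprincipal ultrapower of $\IR$. Let $A\subset\mathcal P(\IK)$ be the ultraproduct of the $A_r$, and let $P\in\IK\llb y\rrb$ be the coefficientwise ultralimit of the $P_r$. Then $P\circ\psi=0$ for all $\psi\in A$.

Write $\psi_v$ for the mapping with coefficient vector $v$. Let $\fp_1,\ldots,\fp_n\subset\IK[v]$ be the minimal primes of the ideal of $A$. Each $\fp_i$ has a zero $v_i\in A$. Every $t$-coefficient of $P\circ\psi_v$ is a polynomial in $v$ that lies in all the $\fp_i$. Hence
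\begin{equation}\label{eq:nested}
P(y)\in\big(y-\psi_v(t),\,\fp_i\big)\,\IK\llb y,v-v_i,t\rrb,\qquad i=1,\ldots,n.
\end{equation}
By nested approximation, \eqref{eq:nested} also holds for an algebraic series $P'(y)$ with $\pi_kP'=\pi_kP$. The $t$-coefficients of $P'\circ\psi_v$ then lie in $\fp_i\IK\llb v-v_i\rrb\cap\IK[v]=\fp_i$. Thus $P'\circ\psi=0$ for all $\psi\in A$.

Being algebraic, $P'$ has the form $P'(0)+z_1(y)$. Here $z(y)$ is the solution with $z(0)=0$ of a square polynomial system $E(y,z)=0$, where $E(0,0)=0$ and $\delta=\det\partial_zE(0,0)\neq0$. The $t$-coefficients of $P'\circ\psi_v$ are universal polynomials in $P'(0)$, $v$, $\delta^{-1}$ and the coefficients of $E$. By Noetherianity, finitely many of these universal polynomials generate the ideal of all of them.

Write $P'(0)$ and $E$ as ultralimits of real data of the same format. These data define convergent series $P'_r$. By {\L}o\'s's theorem, for almost all $r$, we have $\pi_kP'_r=\pi_kP_r$, and the finitely many generators vanish for every $\psi_v\in A_r$. Then $P'_r\circ\psi=0$ for all $\psi\in A_r$, a contradiction.
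\end{proof}

\section{Semialgebraic families with integer parameters}\label{sec:fam}
A \emph{family} will mean a subset of $\IR^p\times\IR^n$ defined by a formula of ordered fields without parameters. A \emph{member of height} $\leq H$ is a fibre over a point $\theta\in\IZ^p$ with all $|\theta_i|\leq H$. We identify mappings with their graphs. The mappings in Theorem \ref{thm:comp} are members of a fixed family.

A first-order construction, applied to boundedly many members of fixed families, gives a member of a fixed family of the same height. This includes definable choice \cite{vdD98}. Below, $H\geq2$, and the exponents $c$ depend only on the families. We set $d(x,Z)=\min\{1,\operatorname{dist}(x,Z)\}$ and $d(x,\emptyset)=1$.

\begin{lemma}\label{lem:growth}
If a nondecreasing function $w:[1,\infty)\to[0,\infty)$ is a member of height $\leq H$, then $w(\tau)\leq(H\tau)^c$.
\end{lemma}

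\begin{proof}
By quantifier elimination, the graph of $w$ is given by sign conditions on finitely many integer polynomials in $(\theta,\tau,w)$. Specialize $\theta$, and let $P(\tau,w)$ be the product of those that do not vanish identically. The graph has empty interior, so $P$ vanishes on it. The degree of $P$ is bounded, and its coefficients are integers of size $\leq H^c$.

Given $\tau$, there is an integer $\tau'\in[\tau,\tau+\deg P+1]$ at which the leading coefficient of $P$ in $w$ is a nonzero integer. Cauchy's bound for roots gives $w(\tau)\leq w(\tau')\leq(H\tau)^c$.
\end{proof}

\begin{lemma}\label{lem:loj}
If $\psi$ and a compact set $Z\subset\IR^d$ have height $\leq H$, then
\[
d\big(a,Q\cap\psi^{-1}(Z)\big)\leq H\,d(\psi(a),Z)^{1/c},\qquad a\in Q.
\]
\end{lemma}

\begin{proof}
Let $w(\tau)$ be the supremum of $1/d(\psi(a),Z)$ over the $a\in Q$ such that $d(a,Q\cap\psi^{-1}(Z))\geq1/\tau$, with $\sup\emptyset=0$. It is finite by compactness. Apply Lemma \ref{lem:growth}.
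\end{proof}

\begin{lemma}\label{lem:lip}
Let a nonempty compact set $E$ and a mapping $u:E\to\IR^p$ be members of height $\leq H$. There is a compact member $Z\subset E$ of height $\leq H$, with $\dim Z<\dim E$, that has the following property. If $x\in E\setminus Z$ and $L\geq(H/d(x,Z))^c$, then $|u(x)|\leq L$, and
\[
|u(x)-u(x')|\leq L|x-x'|\quad\text{for all }x'\in E\text{ with }|x-x'|\leq1/L.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of points that have no neighbourhood in $E$ on which $u$ is Lipschitz. It is closed, and $\dim Z<\dim E$ by $\cC^1$ cell decomposition. Let $w(\tau)$ be the infimum of the $L\geq1$ for which both conclusions hold at all $x\in E$ with $d(x,Z)\geq1/\tau$. It is finite by compactness. Apply Lemma \ref{lem:growth}.
\end{proof}

\section{Proof of the composite function theorem}\label{sec:comp}
We fix $\Psi$ and $H$ as in Theorem \ref{thm:comp}. No exponent below depends on them. We may assume that all functions are real-valued.

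\subsection{The ideal of relations}
The \emph{fibre} over $x\in X$ is the set of pairs $(\psi,a)\in\Psi\times Q$ with $\psi(a)=x$. The \emph{ideal of relations of order} $r$ at $x$ is
\[
\cR_r(x)=\big\{P\in\IR\llb y\rrb:\ P(\psi(a+t)-x)\in(t)^{r+1}\ \text{ for all }(\psi,a)\text{ in the fibre}\big\}.
\]
We write $\De_r(x)=\De(\cR_r(x))$. A function is \emph{$k$-flat} at a point if its derivatives of orders $\leq k$ vanish there.

\begin{lemma}\label{lem:rel}
If $r\geq r(k)$, then $\pi_k\cR_r(x)$ is the space of $k$-jets at $x$ of $\cC^\infty$ functions that vanish on $X$.
\end{lemma}

\begin{proof}
Such jets clearly lie in $\pi_k\cR_r(x)$. Conversely, by Lemma \ref{lem:chev}, an element of $\pi_k\cR_r(x)$ is the jet of an analytic germ whose pullback vanishes near every point of the fibre. Since $\Psi\times Q$ is compact, the germ vanishes on $X$ near $x$. Multiply it by a cutoff function.
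\end{proof}

\subsection{Induction on dimension}

\begin{prop}\label{prop:ind}
Fix a family of compact sets, and integers $j\geq-1$, $k\geq0$. There are $r_*,c$ with the following property. Let $B\subset X$ be a finite union of members of height $\leq H$ and dimension $\leq j$. For every $F\in\cC^\infty(\IR^d)$, there is $F^*\in\cC^k(\IR^d)$ such that $\|F^*\|_{\cC^k}\leq H^c\|F\|_{\Psi,r_*}$ and $(F-F^*)\circ\psi$ is $k$-flat on $Q\cap\psi^{-1}(B)$, for all $\psi\in\Psi$.
\end{prop}

\begin{proof}
If $j=-1$, take $F^*=0$. Assume the result for $j-1$, for all families and all $k$. Set
\[
r'=r(k),\qquad r=r'+k+1,\qquad s=\binom{d+r}{d}.
\]

\smallskip\noindent
\emph{The exceptional set.} Let $\rho\in\{r',r\}$, let $S\subset\{|\be|\leq\rho\}$, and let $\psi_1,\ldots,\psi_s\in\Psi$. We call $(a_1,\ldots,a_s)\in Q^s$ a \emph{witness} at $x$ if $\psi_i(a_i)=x$ for all $i$, and the linear mapping
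\begin{equation}\label{eq:witness}
\IR[y]^S\ni P\longmapsto\Big(\pi_\rho\,P(\psi_i(a_i+t)-x)\Big)_{i=1,\ldots,s}
\end{equation}
is injective. Since $\#S\leq s$, the monomials in $S$ are independent modulo $\cR_\rho(x)$ if and only if there is a witness for some choice of the $\psi_i$.

Put $u(x)=0$ if there is no witness at $x$. Otherwise, put $u(x)=(1,a(x),n(x))$, where $a(x)$ is a definably chosen witness and $n(x)$ is the norm of the inverse of \eqref{eq:witness} on its image. Apply Lemma \ref{lem:lip} to each such $u$, restricted to each union of two of the members that form $B$. Let $B'$ be the union of all the resulting sets $Z$. Then $B'\subset B$ is a finite union of members of a fixed family, of height $\leq H$ and dimension $<j$.

For $x\in B\setminus B'$, write
\[
\tau(x)=d(x,B'),\qquad L(x)=(H/\tau(x))^{c_1},
\]
where $c_1\geq1$ is the exponent from Lemma \ref{lem:lip}. Say that $x'\in B$ is \emph{close} to $x$ if $|x-x'|\leq L(x)^{-(k+3)}$. In that case, $x'\notin B'$, and the first coordinate of every $u$ has the same value at $x$ and $x'$. By Lemma \ref{lem:diag}(2),
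\begin{equation}\label{eq:same}
\De_r(x')=\De_r(x).
\end{equation}

\smallskip\noindent
\emph{Normal forms.} Let $c_2$ be the exponent of Lemma \ref{lem:loj} for the members that form $B'$. Put $\sigma=c_1(k+3)(k+1)$, and choose $k_1>r$ such that $(k_1-r)/c_2\geq\sigma+c_1$. Apply the inductive hypothesis to $B'$ and $k_1$, and subtract the resulting function from $F$. We get $F_1\in\cC^{k_1}(\IR^d)$ such that every $F_1\circ\psi$ is $k_1$-flat over $B'$.

We write $A\lesssim A'$ for $A\leq H^c\|F\|_{\Psi,r_*}A'$, with suitable fixed $c$ and $r_*\geq k_1$. Thus $\|F_1\|_{\Psi,k_1}\lesssim1$. By Taylor's formula and Lemma \ref{lem:loj}, the derivatives of order $\leq r$ of $F_1\circ\psi$, at points of the fibre over $x$, are $\lesssim\tau(x)^{\sigma+c_1}$.

For $x\in B\setminus B'$, let $P_x$ be the unique polynomial on $\IR^d$ whose expansion at $x$ is supported in $\De_r(x)$ and is congruent to the Taylor polynomial of $F_1$ modulo $\cR_r(x)$. Then $(F_1-P_x)\circ\psi$ is $r$-flat on the fibre over $x$. Using a witness for $S=\De_r(x)$, we find that the coefficients of $P_x$ at $x$ satisfy
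\begin{equation}\label{eq:size}
|P_x|\lesssim\tau(x)^\sigma.
\end{equation}
For $x\in B'$, set $P_x=0$.

\begin{lemma}\label{lem:compare}
If $x'$ is close to $x$, then $|\partial^\be(P_x-P_{x'})(x)|\lesssim|x-x'|^{k+1}$ for all $|\be|\leq k$.
\end{lemma}

\begin{proof}
Write $\delta=|x-x'|$ and $L=L(x)$. Let $P$ be the expansion of $P_x-P_{x'}$ at $x$. By \eqref{eq:same} and translation invariance, $P$ is supported in $\De_r(x)$.

Take $\rho=r'$ and $S=\De_{r'}(x)$, and choose $\psi_1,\ldots,\psi_s$ that admit a witness at $x$. The chosen witnesses satisfy $|a_i(x)-a_i(x')|\leq L\delta\leq1$. The function $(F_1-P_{x'})\circ\psi_i$ is $r$-flat at $a_i(x')$, and its $\cC^{r+1}$ norm is $\lesssim1$. So its $r'$-jet at $a_i(x)$ is $\lesssim(L\delta)^{k+2}$. This jet is also the $r'$-jet of $(P_x-P_{x'})\circ\psi_i$, because $(F_1-P_x)\circ\psi_i$ is $r$-flat at $a_i(x)$.

Let $P'\in\IR[y]^S$ be congruent to $P$ modulo $\cR_{r'}(x)$. Since $n(x)\leq L$, we get
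\[
|P'|\lesssim L(L\delta)^{k+2}\leq\delta^{k+1}.
\]
Now $\pi_k\cR_{r'}(x)=\pi_k\cR_r(x)$, by Lemma \ref{lem:rel}. By Lemma \ref{lem:diag}(3), $\pi_k(P-P')$ is an element of this space supported in $\De_r(x)$, and is therefore zero.
\end{proof}

Let $W_x$ be the Taylor polynomial of $P_x$ of order $k$ at $x$. We claim that, for $x,x'\in B$ with $\delta=|x-x'|\leq1$,
\begin{equation}\label{eq:whitney}
|\partial^\be(W_x-W_{x'})(x)|\lesssim\delta^{k+1-|\be|},\qquad|\be|\leq k.
\end{equation}
Up to a constant, this condition is symmetric in $x$ and $x'$. So we may assume that $d(x',B')\leq d(x,B')$ and $x\notin B'$. If $x'$ is close to $x$, then \eqref{eq:whitney} follows from Lemma \ref{lem:compare} and \eqref{eq:size}. If not, then $\tau(x)^\sigma\leq H^\sigma\delta^{k+1}$, and \eqref{eq:size} suffices.

By Whitney's extension theorem \cite[Ch.\,VI, Thm.\,4]{Ste70}, whose constant does not depend on the closed set, there is $F_2\in\cC^k(\IR^d)$ with jets $W_x$ on $B$ and $\|F_2\|_{\cC^k}\lesssim1$. We take $F^*=F-F_1+F_2$.
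\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Apply Proposition \ref{prop:ind} with $B=X$ and $k=r(m)$. By Lemma \ref{lem:rel}, the $m$-jet of $F-F^*$ at each point is the jet of a $\cC^\infty$ function vanishing on $X$. Whitney's spectral theorem \cite[Ch.\,II, Thm.\,1.3]{Mal66} says that the closure of an ideal of $\cC^m(\IR^d)$ is determined by its $m$-jets at points. So $F-F^*$ is a $\cC^m$ limit, on compact sets, of $\cC^\infty$ functions $h$ vanishing on $X$.

Take $F'=\chi\cdot(F-h)$, where $h$ is a good enough approximation, and $\chi$ is a cutoff function equal to $1$ near $X$, with $\cC^m$ norm bounded independently of $X$. (If $\|F\|_{\Psi,r_*}=0$, take $F'=0$.)

For the last assertion, suppose that the tuples $(F_i\circ\psi)$ converge in $\cC^\infty(Q)^\Psi$. After passing to a subsequence, we can replace $F_{i+1}-F_i$ by a smooth function with the same restriction to $X$ and with $\cC^i$ norm $\leq2^{-i}$. The series of these functions converges in $\cC^\infty(\IR^d)$.
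\end{proof}

\section{Polynomial families of spherical functions}\label{sec:models}

\begin{notation}
Let $(G,K)$ be standard. Fix an Iwasawa decomposition $G_1=M_1AU$, and let $M_0$ be the centralizer of $A$ in $M_1$. After conjugation, $K\subset M:=M_1\times M_2$.

Since $(G_2,M_2)$ is a Gelfand pair, $N$ has step at most two \cite[Thm.\,A]{BJR90}. Write $\fn=\fv\oplus[\fn,\fn]$, where $\fv$ is $M_2$-invariant and carries an invariant inner product. Let $\widetilde N$ be the free two-step group with Lie algebra $\widetilde\fn=\fv\oplus\Lambda^2\fv$. Set
\[
\tG_2=\widetilde N\rtimes M_2,\qquad\tG=G_1\times\tG_2,
\]
and let $p:\tG\to G$ be the natural projection. The pair $(\tG,K)$ need not be a Gelfand pair. We use it because the bracket of $\fn$ may involve transcendental constants.
\end{notation}

\subsection{Algebraic coordinates}
Let $\IA$ be the field of real algebraic numbers. If an equivalence relation is semialgebraic over $\IA$ and has countably many classes, then every class contains an $\IA$-point. Indeed, definable choice gives a countable, hence finite, set of representatives defined over $\IA$.

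There are countably many real semisimple Lie algebras with Cartan involution, up to isomorphism. So $\fg_1$ and its Cartan involution $\theta$ can be defined over $\IA$. Closed subgroups of a compact linear group are real algebraic, and they fall into countably many conjugacy classes \cite{Pal60}. So every closed subgroup of a compact group defined over $\IA$ is conjugate to a subgroup defined over $\IA$.

Embed $M$ in $\operatorname{Aut}(\fg_1,\theta)\times O(\fv)\times O(n')$, using a faithful representation in the last factor. After a change of coordinates, $M$ and $K$ are defined over $\IA$, and so are the normal subgroups $M_1,M_2$. We choose the Lie algebras of $A$ and $U$ over $\IA$, and we use the simple restricted roots as a basis of $\fa^*$.

The algebra $\mathcal U(\tg_\IC)^K$ of $K$-invariants in the enveloping algebra is finitely generated, because its associated graded algebra is. Fix symmetric generators $\widetilde D_1,\ldots,\widetilde D_d$ with algebraic coefficients.

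\subsection{The eigenvalue mapping}
Let $J_2\subset M_2$ be a closed connected subgroup, and let $V$ be a finite-dimensional unitary $J_2$-module. The group $J=M_0^\circ\times J_2$ acts by $(ju)(m,z)=u(mj,j^{-1}z)$ on
\[
\cO=\IC[K\backslash M]\otimes\IC[V].
\]
Here $\IC[K\backslash M]$ is the algebra of $M$-finite functions. Since $M$ is connected, $\cO$ is an integral domain.

\begin{defi}
The pair $(J,V)$ is \emph{admissible} if $\cO$ is a multiplicity-free $J$-module.
\end{defi}

Let $(J,V)$ be admissible. Then $V$ is a sum of inequivalent irreducible modules $V_i$. After conjugation, we can assume that $J$ and the $V_i$ are defined over $\IA$. Let $W$ be the real vector space of pairs $w=(\omega,T)$, where $\omega\in\fv^*$ is $J_2$-fixed and $T=(T_i):\fv\to\bigoplus V_i$ is real-linear and equivariant. We give $W$ coordinates over $\IA$, and use the maximum norm.

For $v\in V$, the operator $B(v)=\langle z,v\rangle-\partial_v$ on $\IC[V]$ is skew-symmetric for the Fock inner product. The formulas
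\[
d\tau_w(x)=i\omega(x)+B(Tx),\qquad d\tau_w(x\wedge x')=-2i\operatorname{Im}\langle Tx,Tx'\rangle\qquad(x,x'\in\fv)
\]
define a unitary representation $\tau_w$ of $\widetilde N$ on the Fock space $\cF$. For $\nu\in\fa_\IC^*$, let $\Pi_{w,\nu}$ be the representation of $\tG$ obtained by normalized induction of $e^\nu\otimes\tau_w$ from $AU\times\widetilde N$. We realize it on $L^2(M,\cF)$, where it commutes with $J$.

The space $\cO$ consists of $K$-fixed smooth vectors. Each $D\in\mathcal U(\tg_\IC)^K$ preserves $\cO$, and so acts by a scalar on each irreducible $J$-summand. Given a highest weight vector $u\in\cO$, put
\[
\vp_{w,\nu,u}(g)=\langle\Pi_{w,\nu}(g)u,u\rangle/\langle u,u\rangle.
\]
This function is analytic, since it is an eigenfunction of an elliptic element of $\mathcal U(\tg_\IC)^K$. Its derivative at the identity along any element of $\mathcal U(\tg_\IC)$ is the eigenvalue of the $K$-average of that element.

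By multiplicity-freeness, $u$ has a definite degree $d_i$ in each $V_i$. It also has a definite type under right translation by $M$, with highest weight $\la(u)$.

The algebra spanned by the highest weight vectors is finitely generated \cite{Gro83}, and its weight spaces are lines. So, up to scalars, the highest weight vectors in $\cO$ are the monomials $\sg^\ga$ in finitely many of them. Likewise, those in $\IC[V]$ are the monomials $\sh^\al$ in nonconstant highest weight vectors $\sh_1,\ldots,\sh_b$. Let $S_j\neq\emptyset$ be the set of $i$ such that $\sh_j$ has positive degree in $V_i$. Let $\Phi(w,\nu,\ga,\al)\in\IC^d$ be the vector of eigenvalues of $\widetilde D_1,\ldots,\widetilde D_d$ on $\sg^\ga\sh^\al$.

\begin{lemma}\label{lem:model}
Let $(J,V)$ be admissible.
\begin{enumerate}
\item Every highest weight vector $u$ is a multiple of some $\sg^\ga\sh^\al$ with $|\ga|\leq C|\la(u)|$.
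\item $\Phi$ is a polynomial mapping with algebraic coefficients.
\item Let $Y\in\mathcal U(\fg_1)$, and let $X\in\mathcal U(\tg_2)$ have order $\leq n$. The eigenvalue of the $K$-average of $YX$ on $\sg^\ga\sh^\al$ is a polynomial of degree $\leq3n$ in $(w,\al)$.
\item If $\{x_k\}$ is an orthonormal basis of $\fv$, then $-\sum x_k^2$ acts on $u$ by
\[
\|\omega\|^2+\sum_i\big(1+2d_i/\dim V_i\big)\|T_i\|^2,
\]
where the norms are Hilbert--Schmidt norms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first check that $\la(uu')=\la(u)+\la(u')$. Generic right translates of $u$ and $u'$ by an element of $M$ have nonzero components of weights $\la(u)$ and $\la(u')$. The product of these components is nonzero. So $\la(u)+\la(u')$ is a weight of the type of $uu'$. That type occurs in the tensor product of the types of $u$ and $u'$, and the equality follows.

Write the linear function $\la(\sg^\ga)$ in integer coordinates. By Gordan's lemma, the monoid of nonnegative integer solutions $(\ga,\la^+,\la^-)$ of $\la(\sg^\ga)=\la^+-\la^-$ is finitely generated. Decompose the solution given by $u$ and the positive and negative parts of $\la(u)$. At most $C|\la(u)|$ of the summands have $(\la^+,\la^-)\neq0$. The others give a highest weight vector of type $0$, that is, an element of $\IC[V]$.

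(2), (3) An element $D$ acts as a differential operator on $M\times V$, whose coefficients are polynomial in $(w,\nu)$. Evaluate $D(\sg^\ga\sh^\al)/\sg^\ga\sh^\al$ at a point where no generator vanishes. The result is a polynomial in $(w,\nu,\ga,\al)$. In (3), the operator has order $\leq n$ in $z$ and degree $\leq2n$ in $w$, which gives the bound.

If $w$ and $\nu$ have rational coordinates, then $\widetilde D_k$ preserves the $\overline{\mathbb Q}$-form of $\cO$. Expand an eigenvector in a basis of $\IC$ over $\overline{\mathbb Q}$. Its finitely many components span an invariant subspace, so the eigenvalue is algebraic. Thus $\Phi$ takes algebraic values on a Zariski dense set of rational points, and its coefficients are algebraic.

(4) The operator acts as $-\sum d\tau_w(x_k)^2$ on $\IC[V]$. It commutes with $J$, so it preserves degrees. Its degree-preserving part is
\[
\|\omega\|^2+\|T\|^2+2\sum_k\langle z,Tx_k\rangle\,\partial_{Tx_k}.
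\]
The last sum is the derivation induced by the equivariant endomorphism $\sum_k\langle\,\cdot\,,Tx_k\rangle Tx_k$ of $V$. By Schur's lemma, this endomorphism equals $\|T_i\|^2/\dim V_i$ on $V_i$.
\end{proof}

\subsection{Tempered parameters}
For each $\nu$, normalized induction of $e^\nu$ from $AU$ makes $\IC[M_1]$ a $(\fg_1,M_1)$-module. A \emph{tempered family} is a triple $(\cW,\nu_0,\fb)$, where $\cW\subset\IC[M_1]$ and $\fb\subset\fa^*$ are subspaces and $\nu_0\in\fa^*$, with the following property. For every $\mu\in\fb$, the space $\cW$ is a submodule for $\nu=\nu_0+i\mu$, and it is the Harish-Chandra module of a tempered unitary representation.

\begin{lemma}\label{lem:tempered}
There are a rational lattice $\Lambda\subset\fa^*$ and a finite list of rational subspaces $\fb$, with the following property. The Harish-Chandra module of every irreducible tempered representation of $G_1$ embeds in $\cW$, with parameter $\nu_0+i\mu$, for some tempered family with $\nu_0\in\Lambda$, $\fb$ in the list, and $\mu\in\fb$. Moreover, $\cW$ is stable and isotypic under right translation by $M_0$.
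\end{lemma}

\begin{proof}
We use three standard results; see \cite{Wal88} and \cite{HC66}.
\begin{enumerate}
\item[(a)] An irreducible tempered representation is a summand of a representation $I_P(\delta,i\mu)$. Here $P=M_PA_PU_P$ is a standard parabolic subgroup, $\delta$ is a discrete series of $M_P$, and $\mu\in\fa_P^*$. All such $I_P(\delta,i\mu)$ are tempered.
\item[(b)] The Harish-Chandra module of $\delta$ embeds in a principal series of $M_P$, with parameters $\sigma\in\widehat M_0$ and $\nu_0\in(\fa\cap\fm_P)_\IC^*$ (Casselman).
\item[(c)] On the semisimple part of $\fm_P$, the infinitesimal characters of discrete series lie in a fixed lattice commensurable with the root lattice.
\end{enumerate}
By (c), $\nu_0$ lies in a fixed rational lattice. Induction in stages embeds $I_P(\delta,i\mu)$ in the principal series of $G_1$ with parameters $(\sigma,\nu_0+i\mu)$. In the compact picture, the image does not depend on $\mu$. Let $\fb=\fa_P^*$, and let $\cW$ be the tensor product of this image with $\sigma^*$, inside the corresponding isotypic part of $\IC[M_1]$.
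\end{proof}

Suppose a finite list of admissible pairs is given. A \emph{label} consists of a pair $(J,V)$ from the list and a triple $(\ga,\nu_0,\fb)$, where $\nu_0$ and $\fb$ are as in Lemma \ref{lem:tempered}, and
\[
\sg^\ga\in\cW\otimes\IC[M_2]\otimes\IC[V]
\]
for some tempered family $(\cW,\nu_0,\fb)$. For an integer $R\geq2$, set
\[
Z_R=\big\{(w,\al)\in W\times\IN^b:\ |w|\leq R,\ \ \al_j|T_i|^2\leq R^2\text{ whenever }i\in S_j\big\}.
\]
Let $\Omega_R$ be the disjoint union of the sets $Z_R\times\fb$, over the finitely many labels with $|\ga|,|\nu_0|\leq R$. Let $\Omega_R^0$ be the subset where $|\mu|\leq R$. To a point $(w,\al,\mu)$ we attach $\nu=\nu_0+i\mu$, the vector $u=\sg^\ga\sh^\al$, the function $\vp=\vp_{w,\nu,u}$, and the value of $\Phi$.

The vector $u$ also lies in $\cW\otimes\IC[M_2]\otimes\IC[V]$. We can therefore regard it as a unit vector of a unitary representation $\pi_1\otimes\pi_2$, where $\pi_1$ is tempered and $\pi_2$ is induced from $\tau_w$. Then
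\begin{equation}\label{eq:coef}
\vp(g_1,g_2)=\langle\pi_1(g_1)\otimes\pi_2(g_2)u,u\rangle,
\end{equation}
because both sides are analytic and have the same derivatives at the identity. In particular, $\Phi$ is real on $\Omega_R$.

\begin{prop}\label{prop:cover}
There are a finite list of admissible pairs and an integer $c$ with the following property. If $R\geq2$ is an integer and $\xi(\vp)\in\Sigma\cap B_R$, then $\vp\circ p$ is the function attached to a point of $\Omega^0_{R^c}$.
\end{prop}

\begin{proof}
The irreducible unitary representation of $G$ given by $\vp$ is weakly contained in $L^2(G)$. So it has the form $\pi_1\otimes\pi_2$, with $\pi_1$ tempered.

By Mackey's theory, $\pi_2$ lies over an irreducible representation $\tau$ of $N$. Let $i\zeta$ be its character on $[\fn,\fn]$. Let $V\subset\fv$ be the orthogonal complement of the radical of the form $\zeta([x,x'])$, and let $T:\fv\to V$ be the orthogonal projection. Polar decomposition gives $V$ a canonical Hermitian structure such that $\zeta([x,x'])=-2\operatorname{Im}\langle Tx,Tx'\rangle$. By the Stone--von Neumann theorem, $\tau\circ p\cong\tau_w$, where $w=(\omega,T)$ and $\omega|_V=0$.

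The stabilizer $M_\tau\subset M_2$ of $\tau$ is that of $(\zeta,\omega)$, and it acts unitarily on $V$. Put $J^+=M_0\times M_\tau$, and let $J$ be its identity component. A compact linear action has finitely many orbit types, and $V$ is a real submodule of $\fv$. So only finitely many pairs $(J,V)$ occur, up to conjugacy.

\smallskip\noindent
\emph{Admissibility.} The $J^+$-isotypic components of $\Pi_{w,\nu}$ are multiples of the representations $I(\sigma_1,\nu)\otimes\pi_{\sigma_2}$ of $G$. Here $I(\sigma_1,\nu)$ is a principal series, and $\pi_{\sigma_2}$, $\sigma_2\in\widehat M_\tau$, runs through the irreducible representations of $G_2$ over $\tau$. For regular imaginary $\nu$, the $I(\sigma_1,\nu)$ are irreducible \cite{Bru56}. Since $(G,K)$ is a Gelfand pair, it follows that $\cO$ is multiplicity-free under $J^+$.

By Frobenius reciprocity, the multiplicities under $J$ are at most $[J^+:J]$. Suppose that $u,u'$ are independent highest weight vectors of the same weight. Since $\cO$ is a domain, the $n+1$ vectors $u^iu'^{\,n-i}$ are independent, for every $n$. This is a contradiction, so $(J,V)$ is admissible.

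\smallskip\noindent
\emph{The parameters.} Embed $\pi_1$ as in Lemma \ref{lem:tempered}, and embed $\pi_2$ in an $M_\tau$-isotypic component of the representation induced from $\tau$. The $K$-fixed vector of $\pi_1\otimes\pi_2$ is an eigenvector of the Casimir operator of $M$, so it is $M$-finite. Its image is a $K$-fixed vector in a single $J^+$-isotypic component, and hence lies in an irreducible $J^+$-submodule of $\cO$. This submodule is contained in $\cW\otimes\IC[M_2]\otimes\IC[V]$.

Choose a highest weight vector $u=\sg^\ga\sh^\al$ in it, as in Lemma \ref{lem:model}(1). Then $\vp\circ p=\vp_{w,\nu,u}$, because the two functions have the same eigenvalues. Since $\sh^\al$ depends only on $z$, the vector $\sg^\ga$ also lies in $\cW\otimes\IC[M_2]\otimes\IC[V]$. So we have a label.

The eigenvalue on $\vp\circ p$ of any fixed $K$-invariant operator is a polynomial in $\xi(\vp)$, and is therefore $O(R^c)$. We use this three times. The Casimir operator of $M$ bounds $\la(u)$, hence $\ga$. The operator in Lemma \ref{lem:model}(4) bounds $w$ and the $\al_j|T_i|^2$, $i\in S_j$. Generators of the centre of $\mathcal U(\fg_1)$ bound the infinitesimal character of $\pi_1$, hence $\nu_0$ and $\mu$.
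\end{proof}

\section{Proof of the extension estimate}\label{sec:local}
We fix the list of admissible pairs given by Proposition \ref{prop:cover}.

\subsection{Transforms of finite degree}
On $\Omega_R$, we have $|\la(u)|\leq CR$ and $(1+d_i)\|T_i\|^2\leq CR^3$. The operator $B(v)$, $v\in V_i$, has norm $\leq2|v|\sqrt{k+1}$ on polynomials of degree $\leq k$ in $V_i$. Let $u'$ be any unit vector of $\pi_1\otimes\pi_2$ with the same $M_2$-type and multidegree as $u$. Then, for $X\in\widetilde\fn$ and $Y\in\fm_2$,
\begin{equation}\label{eq:powers}
\|d\pi_2(X)^nu'\|\leq(C|X|R^2)^n\sqrt{n!},\qquad\|d\pi_2(Y)^nu'\|\leq(C|Y|R)^n.
\end{equation}
The operator $d\pi_2(Y)$ preserves the span of such vectors, and the products $X^iY^j$ span $\mathcal U(\tg_2)$. So $\|d\pi_2(X)u\|$ is bounded on $\Omega_R$, for each fixed $X\in\mathcal U(\tg_2)$.

A \emph{transform of degree} $\leq n$ will mean a function of $(w,\nu,\ga,\al)$ of the form
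\[
\Theta=\sum_k\int_{G_1}f_k(g_1)\,(X_k\vp)(g_1)\,dg_1\qquad\text{(a finite sum)}.
\]
Here the $f_k\in L^2(G_1)$ are supported in $|g_1|\leq n$, and the $X_k\in\mathcal U(\tg_2)$ have order $\leq n$. By \eqref{eq:coef}, $\Theta$ is bounded on $\Omega_R$.

\begin{lemma}\label{lem:transform}
Fix $\ga$, and let $X\in\mathcal U(\tg_2)$ have order $\leq n$. Then $(X\vp)(g_1)$ is a polynomial of degree $\leq3n$ in $(w,\al)$. Its coefficients are analytic in $(g_1,\nu)$, and entire in $\nu$, of exponential type $\leq C|g_1|$.
\end{lemma}

\begin{proof}
For fixed $(w,\al)$, the compact picture expresses $(X\vp)(g_1)$ as an integral over $M$. The integrand is a power $a(g_1^{-1}m)^{-\nu-\rho}$ of the Iwasawa $A$-component, times an analytic function of $(g_1,m)$ that does not depend on $\nu$. This gives the analyticity and the type.

By Lemma \ref{lem:model}(3), every derivative in $g_1$ at the identity is a polynomial of degree $\leq3n$ in $(w,\al)$. These derivatives therefore satisfy a fixed Lagrange interpolation formula, with nodes in $W\times\IN^b$. By analyticity, so does $(X\vp)(g_1)$.
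\end{proof}

\subsection{Covering the parameters by cubes}
The integers $\al_j$ are unbounded on $Z_R$, so infinitely many sheets accumulate as $T_i\to0$. In that region, we replace $\al_j$ by a real variable. A \emph{chart} will mean a mapping $\iota:(0,1]^{e'}\times[0,1]^{e''}\to W\times\IR^b$ whose components are Laurent polynomials in the first group of variables and polynomials in the second.

\begin{lemma}\label{lem:charts}
Let $k,R\geq2$ be integers. Then $Z_R$ is covered by finitely many charts $\iota$ with the following properties.
\begin{enumerate}
\item The number of variables and the exponents are bounded independently of $k$ and $R$. The coefficients are rational, with numerators and denominators $\leq(kR)^c$.
\item If $P(w,\al)$ is a polynomial of degree $\leq k$ that is bounded on $Z_{2R}$, then $P\circ\iota$ is a polynomial, and $\sup|P\circ\iota|\leq2^b\sup_{Z_{2R}}|P|$.
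\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=2k$. Consider a point of $Z_R$, and put $t_i=|T_i|/R\leq1$. Let $I=\{i:t_i\leq1/L\}$. Say that $j$ is \emph{continuous} if $S_j\subset I$.

For $i\notin I$, let $a_i=\lfloor1/t_i\rfloor<L$. If $j$ is not continuous, then $\al_j\leq L^2$, and $\al_j\leq4a_i^2$ for all $i\in S_j\setminus I$. We freeze these $\al_j$.

List the elements $i_1,i_2,\ldots$ of $I$ in order of decreasing $t_i$. For continuous $j$, let $i(j)$ be the first element of $S_j$ in this list. Define a chart by
\begin{gather*}
\varepsilon_{i_n}=s_1\cdots s_n/L,\qquad\omega=R\omega',\qquad\al_j=\be_j/\varepsilon_{i(j)}^2\quad(j\text{ continuous}),\\
T_i=R\,\varepsilon_iT_i'\quad(i\in I),\qquad T_i=(R/a_i)\,T_i'\quad(i\notin I).
\end{gather*}
Here $s_n\in(0,1]$, $\be_j\in[0,1]$, and $|\omega'|,|T_i'|\leq1$; an affine change of variables puts the last two in $[0,1]$. The given point lies in the chart: take $\varepsilon_i=\max\{t_i,\varepsilon\}$, with $\varepsilon>0$ small. There are finitely many charts of this kind, and they satisfy (1).

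Fix all variables except the $\be_j$. Each continuous $\al_j$ then ranges over an interval $[0,l]$ with $l\geq4k^2$. The integer points of this box lie in $Z_{2R}$. By Markov's inequality, a polynomial $P$ of degree $\leq k$ on $[0,l]$ satisfies $\sup|P'|\leq\frac12\sup|P|$. So $\sup|P|$ is at most twice the maximum of $|P|$ at the integers of $[0,l]$. Applying this to each variable in turn gives the bound in (2). Finally, a Laurent polynomial that is bounded on the domain of the chart has no negative powers.
\end{proof}

\begin{prop}\label{prop:ext}
For every $m$, there is $c$ with the following property. If $\Theta$ is a transform of degree $\leq n$ and $R\geq2$ is an integer, then there is $F\in\cC^\infty(\IR^d)$ such that $F\circ\Phi=\Theta$ on $\Omega_R^0$ and
\[
\|F\|_{\cC^m}\leq(nR)^c\sup_{\Omega_{2R}}|\Theta|.
\]
\end{prop}

\begin{proof}
Let $k$ be the sum of $3n$ and the largest degree of the mappings $\Phi$. For each label of $\Omega_R$ and each chart $\iota$, substitute $(w,\al)=\iota(\cdot)$ in $\Phi$ and $\Theta$, and let $\mu$ range affinely over the cube $|\mu|\leq R$ in $\fb$. After adding dummy variables, we get functions $\psi$ and $\Theta_\psi$ of a fixed number $e$ of variables. Let $\Psi$ be the family of all the $\psi$.

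For a fixed label and fixed $\mu$, the mapping $\Phi$ is bounded on $Z_{2R}$. This follows from \eqref{eq:coef} and \eqref{eq:powers}, because $u$ lies in a fixed finite-dimensional $M_1$-isotypic subspace of $\pi_1$, tensored with the space of $\pi_2$. By Lemmas \ref{lem:model}(2) and \ref{lem:charts}, each $\psi$ is thus a real polynomial mapping on $Q$. It has bounded degree, and height $\leq(nR)^c$ over a fixed real number field.

In the same way, $\Theta_\psi$ is a polynomial of degree $\leq Cn$ in the variables of the chart. It is entire in $\mu$, of exponential type $\leq Cn$, and it is bounded by $2^b\sup_{\Omega_{2R}}|\Theta|$ for \emph{all} real $\mu\in\fb$. Bernstein's inequality in $\mu$, and Markov's inequality in the other variables, give
\begin{equation}\label{eq:markov}
\|\Theta_\psi\|_{\cC^r(Q)}\leq(nR)^{c(r)}\sup_{\Omega_{2R}}|\Theta|.
\end{equation}

We claim that the tuple $(\Theta_\psi)$ lies in the closure of the tuples $(F\circ\psi)$. Let $\eta$ be a continuous linear functional on $\cC^\infty(Q)^\Psi$ that annihilates the latter. Let $X\in\mathcal U(\tg_2)$ have order $\leq n$. For each $g_1$, the function $(X\vp)(g_1)$ is bounded on $\Omega_{2R}$. By Lemmas \ref{lem:transform} and \ref{lem:charts}, it defines an element of $\cC^\infty(Q)^\Psi$, which depends analytically on $g_1$.

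Each derivative in $g_1$ at the identity is the eigenvalue of an element of $\mathcal U(\tg_\IC)^K$. It is therefore a polynomial in $\Phi$, and the polynomial does not depend on the label. So the analytic function $g_1\mapsto\eta\big((X\vp)(g_1)\big)$ is flat at the identity, and vanishes identically. Integrating against the $f_k$ shows that $\eta$ annihilates $(\Theta_\psi)$. The claim follows from the Hahn--Banach theorem.

By the last assertion of Theorem \ref{thm:comp}, there is a smooth $F$ with $F\circ\psi=\Theta_\psi$ for all $\psi$. By the first assertion and \eqref{eq:markov}, we can choose it with the required bound.
\end{proof}

\subsection{Approximation of the spherical transform}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose a linear section of $\widetilde\fn\to\fn$, and a bounded Borel logarithm on $M_2$. These lift each $g\in G$ to
\[
\tilde g=(g_1,\exp X\exp Y)\in\tG,\qquad X\in\widetilde\fn,\quad Y\in\fm_2,\quad|Y|\leq C.
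\]
Put $\langle g\rangle=1+|g_1|+|X|$. Each of $\langle g\rangle$ and $1+|g|$ is bounded by a polynomial in the other. We write $\|f\|_{(s)}=\|\langle g\rangle^sf\|_2$.

Herz's inequality (see \cite{CPS07}) says that $\|\pi_1(h)\|\leq C\|(1+|g_1|)^ch\|_2$, for all tempered $\pi_1$ and all functions $h$ on $G_1$. Let $v(g_2)$ be a measurable family of vectors of norm $\leq1$. Integrating over $G_2$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:RD}
\Big|\int_Gf(g)\,\big\langle(\pi_1(g_1)\otimes1)\,v(g_2),u\big\rangle\,dg\Big|\leq C\|f\|_{(c_0)},
\end{equation}
for a fixed $c_0$. By \eqref{eq:coef}, Proposition \ref{prop:cover} and duality, this gives the first assertion of the theorem.

Now let $f\in\Sch$ and $f^\vee(g)=f(g^{-1})$. On $\Omega_{2R}$, define
\begin{align*}
\hat f&=\int_Gf^\vee(g)\,\vp(\tilde g)\,dg,\\
\Theta_n&=\int_{\langle g\rangle\leq\rho_n}f^\vee(g)\sum_{i,j<n}\frac{(X^iY^j\vp)(g_1)}{i!\,j!}\,dg,\qquad\text{where }\ \rho_n=\frac{\sqrt n}{C_1R^2}.
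\end{align*}
Then $\Theta_n$ is a transform of degree $\leq2n$. Choose $C_1$ large. If $\langle g\rangle\leq\rho_n$, then Taylor's formula and \eqref{eq:powers} give
\[
\Big\|\pi_2(\exp X\exp Y)u-\sum_{i,j<n}\frac{d\pi_2(X^iY^j)u}{i!\,j!}\Big\|\leq3\cdot2^{-n}.
\]
Apply \eqref{eq:RD} to this remainder, and also to the part of $f^\vee$ where $\langle g\rangle>\rho_n$. For every $s$, we obtain
\[
\sup_{\Omega_{2R}}|\hat f-\Theta_n|\leq C_s\,R^{4s}\,n^{-s}\,\|f^\vee\|_{(c_0+2s)}.
\]

Thus $\hat f=\Theta_1+\sum_{j\geq1}(\Theta_{2^j}-\Theta_{2^{j-1}})$. Apply Proposition \ref{prop:ext} to each term, and choose $s$ large in terms of $m$. We get smooth functions $F_{j,m}$, $j\geq0$, that represent the terms on $\Omega_R^0$, such that
\[
\|F_{j,m}\|_{\cC^m}\leq C\,R^c\,2^{-j}\,\|f^\vee\|_{(c)},
\]
where $C$ and $c$ depend on $m$.

Fix $m$, and assume that $f\neq0$. Choose $0=j_m<j_{m+1}<\cdots$ such that $\sum_{j\geq j_{m'}}\|F_{j,m'}\|_{\cC^{m'}}\leq2^{-m'}\|f\|_2$ for all $m'>m$. Use $F_{j,m'}$ for the indices $j_{m'}\leq j<j_{m'+1}$. The sum $\widetilde F$ of these functions is $\cC^\infty$. It satisfies $\widetilde F\circ\Phi=\hat f$ on $\Omega_R^0$, and $\|\widetilde F\|_{\cC^m}\leq CR^c\|f^\vee\|_{(c)}$.

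Finally, there is a real polynomial mapping $P:\IR^\ell\to\IR^d$ such that the eigenvalues of the $\widetilde D_k$ on $\vp\circ p$ are $P(\xi(\vp))$, whenever $\xi(\vp)\in\Sigma$. Construct $\widetilde F$ with $R$ replaced by the power of $\lceil R\rceil$ given by Proposition \ref{prop:cover}. Then $F=\widetilde F\circ P$ has the required properties.
\end{proof}

\section{The inverse transform}\label{sec:inverse}
For groups of polynomial growth, the following is due to Martini \cite{Mar11}; see \cite[\S5]{ADR21}. We use the classical method of functional calculus by Fourier inversion, in a form that needs no growth assumption.

\begin{prop}\label{prop:inverse}
For every $F\in\cS(\IR^\ell)$, there is $f\in\Sch$ whose Plancherel transform is $F|_\Sigma$. The resulting mapping $\cS(\Sigma)\to\Sch$ is continuous.
\end{prop}

\begin{proof}
Convolving $|g|$ with a bi-invariant bump function, we get a smooth bi-invariant function $\varrho$ such that $\varrho-|g|$ and all left-invariant derivatives of $\varrho$ of positive order are bounded. Say that a bounded operator $E$ on $L^2(K\backslash G/K)$ is \emph{regular} if $t\mapsto e^{it\varrho}Ee^{-it\varrho}$ is smooth in norm. A regular operator preserves the space of functions $h$ such that $\varrho^sh\in L^2$ for all $s$.

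Let $2n$ be at least the order of every $D_j$. Conjugating an invariant differential operator by $e^{it\varrho}$ gives a polynomial in $t$, whose coefficients are bounded between the appropriate Sobolev spaces. By ellipticity, the commuting self-adjoint operators
\[
E_0=(1+\mathcal L)^{-1},\qquad E_j=D_j(1+\mathcal L)^{-n}\quad(j=1,\ldots,\ell)
\]
are therefore regular. By Duhamel's formula, the $k$th derivative in $t$ of the conjugate of $\exp(i\sum\la_jE_j)$ is $O((1+|\la|)^k)$, locally uniformly in $t$. Fourier inversion then shows that every smooth function of $(E_0,\ldots,E_\ell)$ is regular.

Write $\mathcal L=P(D_1,\ldots,D_\ell)$, where $P$ is a real polynomial. Choose $\chi\in\cC^\infty_c((\frac12,2))$ with $\chi(1)=1$. For $e_0>0$ and $e'\in\IR^\ell$, set
\[
F_0(e_0,e')=F(\xi)\,\chi\big(e_0(1+P(\xi))\big),\qquad\text{where }\ \xi=e'/e_0^n.
\]
On the support of $F_0$, the norm $|\xi|$ grows at least like a negative power of $e_0$, as $e_0\to0$. So $F_0$ extends smoothly by zero to $e_0\leq0$. Hence $F(D)=F_0(E_0,\ldots,E_\ell)$ is regular, for every Schwartz function $F$.

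For large $k$, a parametrix gives $\delta_K=(1+\mathcal L)^kh_1+h_2$, where $\delta_K$ is the Dirac measure at the origin of $G/K$, and $h_1,h_2$ are continuous, bi-invariant and compactly supported. Set
\[
f=\big((1+P)^kF\big)(D)\,h_1+F(D)\,h_2.
\]
The transform of $f$ is $F|_\Sigma$, and $\varrho^sf\in L^2$ for all $s$. The same argument with $P^jF$ in place of $F$ applies to $\mathcal L^jf$. So $f\in\Sch$. The mapping $F\mapsto f$ is continuous into $L^2$, and hence into $\Sch$, by the closed graph theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ank91} J.-P. Anker, \emph{The spherical Fourier transform of rapidly decreasing functions}, J. Funct. Anal. \textbf{96} (1991), 331--349.

\bibitem{Art75} J. Arthur, \emph{A theorem on the Schwartz space of a reductive Lie group}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975), 4718--4719.

\bibitem{ADR09} F. Astengo, B. Di Blasio and F. Ricci, \emph{Gelfand pairs on the Heisenberg group and Schwartz functions}, J. Funct. Anal. \textbf{256} (2009), 1565--1587.

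\bibitem{ADR21} F. Astengo, B. Di Blasio and F. Ricci, \emph{On the Schwartz correspondence for Gelfand pairs of polynomial growth}, Rend. Lincei Mat. Appl. \textbf{32} (2021); arXiv:2101.05378.

\bibitem{ADR24} F. Astengo, B. Di Blasio and F. Ricci, \emph{Schwartz correspondence for real motion groups in low dimensions}, arXiv:2402.10848; \emph{The Schwartz correspondence for the complex motion group on $\IC^2$}, arXiv:2105.13045.

\bibitem{BDLD79} J. Becker, J. Denef, L. Lipshitz and L. van den Dries, \emph{Ultraproducts and approximation in local rings I}, Invent. Math. \textbf{51} (1979), 189--203.

\bibitem{BJR90} C. Benson, J. Jenkins and G. Ratcliff, \emph{On Gelfand pairs associated with solvable Lie groups}, Trans. Amer. Math. Soc. \textbf{321} (1990), 85--116.

\bibitem{Ber88} J. Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. \textbf{5} (1988), 663--710.

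\bibitem{BCM21} E. Bierstone, J.-B. Campesato and P.D. Milman, \emph{$\cC^m$ solutions of semialgebraic or definable equations}, Adv. Math. \textbf{385} (2021), 107777.

\bibitem{BM82} E. Bierstone and P.D. Milman, \emph{Composite differentiable functions}, Ann. of Math. \textbf{116} (1982), 541--558.

\bibitem{BMP96} E. Bierstone, P.D. Milman and W. Paw{\l}ucki, \emph{Composite differentiable functions}, Duke Math. J. \textbf{83} (1996), 607--620.

\bibitem{Bru56} F. Bruhat, \emph{Sur les repr\'esentations induites des groupes de Lie}, Bull. Soc. Math. France \textbf{84} (1956), 97--205.

\bibitem{CPR19} F.-J. Castro-Jim\'enez, D. Popescu and G. Rond, \emph{Linear nested Artin approximation theorem for algebraic power series}, Manuscripta Math. \textbf{158} (2019); arXiv:1511.09275.

\bibitem{CPS07} I. Chatterji, C. Pittet and L. Saloff-Coste, \emph{Connected Lie groups and property RD}, Duke Math. J. \textbf{137} (2007), 511--536.

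\bibitem{vdD98} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{Fer07} F. Ferrari Ruffino, \emph{The topology of the spectrum for Gelfand pairs on Lie groups}, Boll. Unione Mat. Ital. \textbf{10} (2007), 569--579.

\bibitem{FRY12} V. Fischer, F. Ricci and O. Yakimova, \emph{Nilpotent Gelfand pairs and spherical transforms of Schwartz functions I, II, III}, arXiv:1002.3630, 1008.4699, 1210.7962.

\bibitem{FRY18} V. Fischer, F. Ricci and O. Yakimova, \emph{Nilpotent Gelfand pairs and Schwartz extensions of spherical transforms via quotient pairs}, J. Funct. Anal. \textbf{274} (2018), 1076--1128.

\bibitem{Gro83} F. Grosshans, \emph{The invariants of unipotent radicals of parabolic subgroups}, Invent. Math. \textbf{73} (1983), 1--9.

\bibitem{HC66} Harish-Chandra, \emph{Spherical functions on a semisimple Lie group I, II}, Amer. J. Math. \textbf{80} (1958); \emph{Discrete series for semisimple Lie groups II}, Acta Math. \textbf{116} (1966), 1--111.

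\bibitem{Kno98} F. Knop, \emph{Some remarks on multiplicity free spaces}, in Representation theories and algebraic geometry, Kluwer, 1998, 301--317.

\bibitem{Mal66} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford Univ. Press, 1966.

\bibitem{Mar11} A. Martini, \emph{Spectral theory for commutative algebras of differential operators on Lie groups}, J. Funct. Anal. \textbf{260} (2011), 2767--2814.

\bibitem{Pal60} R. Palais, \emph{The classification of $G$-spaces}, Mem. Amer. Math. Soc. \textbf{36} (1960).

\bibitem{PP86} W. Paw{\l}ucki and W. Ple\'sniak, \emph{Markov's inequality and $C^\infty$ functions on sets with polynomial cusps}, Math. Ann. \textbf{275} (1986), 467--480.

\bibitem{Pop86} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem{Sch75} G. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology \textbf{14} (1975), 63--68.

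\bibitem{Ste70} E.M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.

\bibitem{Vin01} E.B. Vinberg, \emph{Commutative homogeneous spaces and co-isotropic symplectic actions}, Russian Math. Surveys \textbf{56} (2001), 1--60.

\bibitem{Wal88} N. Wallach, \emph{Real reductive groups I}, Academic Press, 1988.

\bibitem{Wol07} J.A. Wolf, \emph{Harmonic analysis on commutative spaces}, Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
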